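\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\mass}{\mathrm{mass}}
\newcommand{\slot}{\mathrm{slot}}

\title{Online Load Balancing and the Power of Known Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \emph{online load balancing}, each arriving job must be placed immediately on one of $m$ unrelated machines, with the aim of minimizing the makespan. The best competitive ratio for adversarial jobs is $\Theta(\log m)$. Bansal, Prabhu, Singla and Sundaram recently obtained the optimal ratio $O(\log\log m)$ when the jobs are i.i.d.\ uniform edges of a known graph, so that each job has unit size and two choices. They asked whether $\mathrm{poly}(\log\log m)$ is possible on unrelated machines, and whether the graph has to be known.

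\medskip
We answer both questions. Our main result is an $O(\log\log m)$-competitive algorithm on unrelated machines for jobs drawn independently from arbitrary known distributions. The distributions may differ from job to job, and the arrival order may be adversarial. This ratio is optimal up to a constant factor. The algorithm lets a job consider machines that the offline solution uses more and more rarely, and the analysis shows that every local obstruction it meets contains an improbable \emph{seed}. We also prove that if the base graph is unknown, every algorithm is $\Omega(\sqrt{\log m})$-competitive, even for i.i.d.\ graph balancing.
\end{abstract}

\section{Introduction}

In \emph{online load balancing on unrelated machines}, jobs are presented one at a time. A job specifies its processing time on each of $m$ machines and must be placed at once. The objective is the \emph{makespan}, the largest total processing time on a machine. For adversarial inputs the optimal competitive ratio is $\Theta(\log m)$~\cite{ANR92,AAFPW97}. The lower bound holds already for \emph{graph balancing}, where machines are vertices and a job is an edge that adds one unit of load to either endpoint.

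When jobs are drawn from known distributions, the usual benchmark is the expected offline optimum. This leads to the following question.

\begin{quote}
\emph{What is the best competitive ratio on unrelated machines when the jobs are independent and their distributions are known?}
\end{quote}

\textbf{Two Choices.}
For uniformly random edges of the complete graph, Azar, Broder, Karlin and Upfal~\cite{ABKU94} showed that the answer is $\Theta(\log\log m)$. Kenthapadi and Panigrahy~\cite{KP06} extended the upper bound to regular graphs. Recently Bansal, Prabhu, Singla and Sundaram~\cite{BPSS26} extended it to every known base graph, by decomposing the graph into $O(\log\log m)$ bipartite pieces with controlled degrees on the two sides.

\textbf{Beyond Two Choices.}
That decomposition relies on each job having two endpoints and unit size. Its authors ask whether a ratio of $\mathrm{poly}(\log\log m)$ is possible on unrelated machines, and point out that even hypergraphs need new techniques~\cite[Direction~1]{BPSS26}. To our knowledge, the best general bound so far is $O(\log m/\log\log m)$. It follows from independent rounding of the expected instance, and for i.i.d.\ jobs also from the random-order algorithm of Im, Kumar, Li, Petety and Purohit~\cite{IKLPP24}.

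\subsection{Our Results and High-Level Overview}

We show that the two-choice bound holds in full generality.

\begin{theorem}\label{thm:main}
Suppose the processing vectors of $T$ jobs on $m\ge3$ unrelated machines are drawn independently from known distributions $\mathcal D_1,\dots,\mathcal D_T$. There is a randomized online algorithm whose expected makespan is $O(\log\log m)$ times the expected offline optimum. This holds for every $T$, even if the arrival order is chosen by an adversary who sees all the jobs.
\end{theorem}

The lower bound of~\cite{ABKU94} makes Theorem~\ref{thm:main} optimal up to a constant factor. The main theorem of~\cite{BPSS26} is the special case in which all $\mathcal D_t$ are uniform on the edges of one graph.

The remaining hypothesis is that the distributions are known. It cannot be dropped, even in that special case. This answers the question on unknown base graphs in~\cite[Direction~2]{BPSS26}.

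\begin{theorem}\label{thm:lb}
For infinitely many $n$ there is a $T\le n$ with the following property. For every randomized algorithm that is not told the base graph, there is an $n$-vertex base graph on which the algorithm is $\Omega(\sqrt{\log n})$-competitive for $T$ i.i.d.\ uniform edges.
\end{theorem}

The proof of Theorem~\ref{thm:main} has four ingredients.

\textbf{(1) Candidate Sets.}
Each job samples a list of machines from the marginals of an offline solution, and first tries the head of its list, subject to a threshold. A job that overflows receives a \emph{level} $k$. It may then use a prefix of its list that misses only $F_k^{-1/2}$ of the probability, where $F_{k+1}=F_k^2$. A machine is a level-$k$ candidate of at most $F_k$ jobs in expectation.

\textbf{(2) Seeds.}
A set of jobs that cannot be scheduled with constant makespan on its level-$k$ candidates is a \emph{violator}. Our structural lemma says that, in a fractional sense, every violator contains a \emph{seed}, and that the seeds touching any one machine have total probability at most $F_k^{-10}$. This takes the place of the graph decomposition.

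\textbf{(3) Level-Greedy.}
When a violator appears, the algorithm closes its machines to that level. It also keeps the levels of the jobs on each machine nearly monotone in time. A single exponential potential can then serve all levels. Each level costs only a constant factor in the potential, and hence an additive constant in the load.

\textbf{(4) Witness Trees.}
Overflowing jobs form clusters of size $O(\log m)$. Reaching a job from one of its level-$k$ candidates costs a factor $F_k$ in a union bound. We explore a cluster in an order that lets us charge all such factors to seeds, using each seed once.

\textbf{Organization.}
Section~\ref{sec:prelim} defines the problem and the candidate sets. Section~\ref{sec:seeds} constructs the seeds. Section~\ref{sec:algo} gives the algorithm and proves Theorem~\ref{thm:main}. Section~\ref{sec:lb} proves Theorem~\ref{thm:lb}, and Section~\ref{sec:concl} lists open problems.

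\subsection{Further Related Work}

\emph{Shattering.}
Our outer plan is to apply a threshold, show with witness trees that the leftover jobs form small components, and run an adversarial algorithm on each component. This is the plan of~\cite{BPSS26}, from which we also take the doubly exponential scales. It goes back to Beck~\cite{Beck91}. Lattanzi et al.~\cite{LLMV20} and Li and Xian~\cite{LX21} use it to round fractional schedules online, but they need a good fractional schedule of the realized instance as input.

\emph{Other stochastic models.}
If the optimum exceeds the largest job size by a logarithmic factor, ratios close to $1$ are possible in random order~\cite{GM16} and with one sample per distribution~\cite{FSW26}. Conditional marginals of the offline optimum are used for correlated arrivals in~\cite{KMPS26}. Convex objectives with two-choice Poisson arrivals are studied in~\cite{HLLXY26}. For random order, \cite{IKLPP24} proves an $\Omega(\sqrt{\log m})$ lower bound on trees. Theorem~\ref{thm:lb} borrows its geometric arrival rates and its symmetry argument. It needs a different instance, because sampling a tree with replacement repeats edges and inflates the optimum.

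\emph{Fractional covers.}
The duality in Section~\ref{sec:seeds} between fractional covers and spread measures comes from the theory of expectation thresholds~\cite{Tal10,FKNP21}. We need a cover that is cheap at every machine, and we prove its existence directly.

\section{Preliminaries and Preprocessing}\label{sec:prelim}

We first normalize the instance. We then fix an offline solution and derive from it everything that the algorithm uses. No attempt is made to optimize constants.

\subsection{Problem Definition}

\begin{definition}[Load Balancing with Independent Jobs]
We are given distributions $\mathcal D_1,\dots,\mathcal D_T$ on $[0,\infty]^m$. Job $t$ has an independent vector $p_t\sim\mathcal D_t$ and takes time $p_t(i)$ on machine $i$. The jobs arrive in any order. On arrival, job $t$ reveals $(t,p_t)$ and must be assigned irrevocably. We write $M^*$ for the optimal offline makespan and $\opt=\E[M^*]$.
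\end{definition}

We assume $0<\opt<\infty$, since the other cases are trivial. The truncation in the next claim is standard~\cite{KRT00}.

\begin{claim}\label{cl:norm}
It suffices to achieve expected makespan $O(\log\log m)$ on instances with the following properties. Each $\mathcal D_t$ has finite support, every vector lies in $([0,1]\cup\{\infty\})^m$ and has a finite entry, and $\Pr[M^*\le1]\ge1/2$.
\end{claim}
\begin{proof}
Let $\theta=2\,\opt$ and $Y_t=\min_ip_t(i)$. We have $\max_tY_t\le M^*$ and $\Pr[M^*\le\theta]\ge1/2$. By independence,
\[
\opt\ \ge\ \sum_t\E\big[Y_t\mathbf 1_{Y_t>\theta}\big]\Pr[Y_{t'}\le\theta\text{ for all }t'\ne t]\ \ge\ \tfrac12\sum_t\E\big[Y_t\mathbf 1_{Y_t>\theta}\big].
\]
So we may send each job with $Y_t>\theta$ to its fastest machine, at expected cost at most $2\,\opt$, and replace it by the zero vector. In the other vectors, replace entries above $\theta$ by $\infty$ and round the rest up to multiples of $\theta/T$. Whenever the old optimum is at most $\theta$, the new one is at most $2\theta$. Finally divide by $2\theta$.
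\end{proof}

We work with such an instance until the end of Section~\ref{subsec:clusters}.

\subsection{An Offline Guide}

\begin{fact}[{\cite[Theorem~3.1.1]{Tal95}}]
Let $X=(X_1,\dots,X_T)$ have independent coordinates, and let $A$ be a set with $\Pr[X\in A]>0$. Let $f(X)$ be the minimum, over $X',X''\in A$, of the number of $t$ with $X_t\notin\{X'_t,X''_t\}$. Then $\E[2^{f(X)}]\le\Pr[X\in A]^{-2}$.
\end{fact}

Apply this with $A=\{M^*\le1\}$, which gives $\E[f]\le2$ by Jensen's inequality. Given an instance, choose minimizers $X',X''$. Schedule each job that agrees with one of them as in an optimal schedule of that instance, and send the other jobs to a dummy machine $\bot$. This defines an offline assignment $\sigma$. Every real machine always has load at most $2$ under $\sigma$, and $\bot$ receives at most $2$ jobs in expectation.

Let $x_{t,p}(i)=\Pr[\sigma\text{ sends job }t\text{ to }i\mid p_t=p]$. For every real machine $i$,
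\begin{equation}\label{eq:guide}
\sum_{t,p}\Pr[p_t=p]\,x_{t,p}(i)\,p(i)\le2,\qquad\text{and}\qquad\sum_{t,p}\Pr[p_t=p]\,x_{t,p}(\bot)\le2,
\end{equation}
where terms with $x_{t,p}(i)=0$ are omitted.

\textbf{Lists and types.}
A job $t$ with vector $p$ draws an independent random \emph{list} $\omega$. This is an ordering of the support of $x_{t,p}$, obtained by sampling without replacement with probabilities proportional to $x_{t,p}$. Its first entry is the job's \emph{primary} machine. The triple $j=(t,p,\omega)$ is the job's \emph{type}, and $\mu(j)>0$ is its probability. Let $R$ be the random set of the $T$ realized types. We identify a job with its type.

A set $S$ of types is \emph{consistent} if its indices $t$ are distinct. In that case $\Pr[S\subseteq R]=\mu(S):=\prod_{j\in S}\mu(j)$. For any set $J$ of types we write $\mass(J)=\sum_{j\in J}\mu(j)$.

\subsection{Slots, Bins and Candidate Sets}

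Fix the parameters
\[
N=\lceil6\log_2m\rceil,\qquad B=N+1,\qquad F_1=\max\{B^4,2^{120}\},\qquad F_{k+1}=F_k^2 .
\]
We use the grouping of Shmoys and Tardos~\cite{ST93} twice. Consider items with masses in $(0,1]$ and sizes in $[0,1]$, such that the sum of mass times size is at most $2$. To \emph{cut them at $h$}, sort them by nonincreasing size and form consecutive groups, closing a group as soon as its mass reaches $h$. Every group has mass less than $h+1$. The largest size in a group is at most the mass-weighted average size in the previous group. Hence the largest sizes of all groups after the first sum to at most $2/h$.

\textbf{Slots.}
A type is \emph{large} if its primary machine $i$ is real and $p(i)>1/\ln m$. For each $i$, take the large types with primary machine $i$, with masses $\mu(j)$ and sizes $p(i)$, and cut them at $1$. The groups are the \emph{slots} of $i$, and $\slot(j)$ is the one containing $j$. By~\eqref{eq:guide}, machine $i$ has at most $2\ln m+1$ slots, and their largest sizes sum to at most $3$.

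\textbf{Bins.}
For each real $i$, take the pairs $(t,p)$ with $x_{t,p}(i)>0$, with masses $\Pr[p_t=p]\,x_{t,p}(i)$ and sizes $p(i)$, and cut them at $N$. The groups are the \emph{bins} of $i$. The first is its \emph{main} bin and the others are \emph{auxiliary}. We regard $\bot$ as one more bin, so every bin has mass at most $B$.

Each entry of a job's list now determines a bin, and so does the choice of $\sigma$ for that job. The \emph{virtual size} $s_{jv}$ of a type $j$ in a bin $v$ of its list is $p(i)$ if $v$ is the main bin of $i$, and $0$ otherwise. Under $\sigma$, every bin has virtual load at most $2$.

\begin{definition}[Candidate Sets]
For a large type $j=(t,p,\omega)$ and $k\ge1$, take the shortest prefix of $\omega$ with $x_{t,p}$-probability at least $1-F_k^{-1/2}$. If it has more than $B$ entries, keep the first $B$ and call $j$ \emph{$k$-saturated}. The set $H_k(j)$ consists of the bins of the entries kept.
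\end{definition}

\begin{claim}\label{cl:cand}
The candidate sets have the following properties.
\begin{enumerate}[label=(\roman*),nosep]
\item $H_1(j)\subseteq H_2(j)\subseteq\cdots$, and these sets contain the main bin of the primary machine of $j$.
\item For every bin $v$, we have $\mass\{j:v\in H_k(j)\}\le F_k$.
\item If $j$ is not $k$-saturated, then given $j\in R$, the assignment $\sigma$ sends $j$ outside $H_k(j)$ with probability at most $F_k^{-1/2}$.
\end{enumerate}
\end{claim}
\begin{proof}
The pairs with $p(i)>1/\ln m$ come first and have mass at most $2\ln m<N$. So they lie in the main bin of $i$, which gives (i).

For (ii), an entry is in the prefix only if probability more than $F_k^{-1/2}$ remained when it was drawn. So $i$ is the $r$th entry of the prefix with probability at most $x_{t,p}(i)F_k^{1/2}$. Summing over $r\le B$ and over the pairs in $v$ gives at most $B^2F_k^{1/2}\le F_k$.

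Part (iii) holds because $\sigma$ does not depend on the lists.
\end{proof}

\section{Violators and Seeds}\label{sec:seeds}

Fix a level $k$, and write $F=F_k$ and $H=H_k$. Let $J$ be the set of large types that are not $k$-saturated, and let $H(S)=\bigcup_{j\in S}H(j)$. Set $q=224$ and $C=256q+1$.

\begin{definition}[Violators]
A consistent set $W\subseteq J$ is \emph{$c$-feasible} if each $j\in W$ can be split fractionally among the bins of $H(j)$ so that every bin has virtual load at most $c$. It is a \emph{level-$k$ violator} if it is not $C$-feasible.
\end{definition}

The goal of this section is the following lemma.

\begin{lemma}[Seeds]\label{lem:seeds}
There is a function $g_k\ge0$ on the nonempty consistent subsets of $J$ such that
\begin{align}
\sum_{S\subseteq W}g_k(S)&\ge2^{-|W|}&&\text{for every level-$k$ violator }W,\label{eq:cover}\\
\sum_{S:\,v\in H(S)}g_k(S)\,\mu(S)\,16^{|S|}&\le F^{-10}&&\text{for every bin }v.\label{eq:cheap}
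\end{align}
\end{lemma}

We call the sets with $g_k(S)>0$ \emph{level-$k$ seeds}. The loss $2^{-|W|}$ in~\eqref{eq:cover} will be harmless, and it lets us use a plain second-moment argument.

\subsection{Smoothing the Offline Solution}

The assignment $\sigma$ leaves $H(j)$ with probability up to $F^{-1/2}$, which is too large for~\eqref{eq:cheap}. We first reduce this probability to a high power of $1/F$, at a constant cost in load. Let $\varepsilon=2^{226}F^{-28}$.

\begin{lemma}\label{lem:smooth}
For each realization $R$ one can mark some jobs of $R\cap J$ as \emph{escaping} so that the other jobs of $R\cap J$ are $4q$-feasible, and $\Pr[j\text{ escapes}\mid j\in R]\le\varepsilon$ for all $j\in J$.
\end{lemma}
\begin{proof}
Give each index $t$ an independent uniform color $\chi_t\in[q]$. For $c\in[q]$, form an instance $R^c$ by keeping the jobs of $R$ of color $c$ and resampling all the others, independently for each $c$. Let $y_{tv}$ be the probability, given $R$, that $\sigma$ sends job $t$ of $R^{\chi_t}$ to bin $v$. Each of the $q$ instances puts virtual load at most $2$ on a bin, so the fractional assignment $y$ has virtual load at most $2q$.

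Say that a job $j\in R\cap J$ with index $t$ escapes if $\sum_{v\notin H(j)}y_{tv}>1/2$. Restricting the other jobs to their candidate sets and rescaling shows that they are $4q$-feasible.

Now condition on $j\in R$. Let $R^{c,t}$ be $R^c$ with its job $t$ replaced by $j$. Let $Y$ count the colors $c$ for which $\sigma$ sends job $t$ of $R^{c,t}$ outside $H(j)$. The instances $R^{c,t}$ do not depend on $\chi_t$, and $R^{\chi_t}=R^{\chi_t,t}$. Therefore
\[
\sum_{v\notin H(j)}y_{tv}=\E[Y/q\mid R]\le\tfrac14+\Pr[Y>q/4\mid R].
\]
Given only $j\in R$ and the colors, the instances $R^{1,t},\dots,R^{q,t}$ are independent, since they keep disjoint parts of $R\setminus\{j\}$. Each has the law of $R$ given $j\in R$. By Claim~\ref{cl:cand}(iii), $Y$ is binomial with $q$ trials and success probability at most $F^{-1/2}$. Markov's inequality bounds the probability of escaping by $4\Pr[Y>q/4]\le4\cdot2^qF^{-q/8}=\varepsilon$.
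\end{proof}

\subsection{Spread Families of Infeasible Sets}

For nonnegative weights $\nu$ on sets, write $\nu[S]=\sum_{W\supseteq S}\nu(W)$.

\begin{lemma}\label{lem:pack}
Let $J'\subseteq J$. Let $\nu\ge0$ be supported on consistent subsets of $J'$ that are not $128q$-feasible. If $\nu[S]\le32^{|S|}\mu(S)$ for all nonempty consistent $S$, then
\[
\sum_W\nu(W)\,2^{-|W|}\le32\,\varepsilon\,\mass(J').
\]
\end{lemma}
\begin{proof}
Take $32$ independent realizations, and call job $t$ of the $c$th realization the \emph{cell} $(t,c)$. A \emph{placement} of $W$ chooses one of the $32$ realizations for each $j\in W$, and so occupies $|W|$ cells. It is \emph{present} if these cells hold the corresponding types, which has probability $\mu(W)$. Keep each present placement of $W$ independently with probability $\nu(W)/(32^{|W|}\mu(W))\le1$. The expected number of kept placements of $W$ is $\nu(W)$.

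Let $n(P)$ count the kept placements that share a cell with $P$, including $P$ itself. Condition on a placement $P$ of $W$ being kept. Any other kept placement, of a set $W'$ say, that meets $P$ shares with it the cells of some nonempty $S\subseteq W\cap W'$. Given $S$ and $W'$, there are at most $32^{|W'|-|S|}$ such placements, and each is present with probability $\mu(W')/\mu(S)$. Hence
\[
\E[n(P)\mid P\text{ kept}]\le1+\sum_{\emptyset\ne S\subseteq W}\frac{\nu[S]}{32^{|S|}\mu(S)}\le2^{|W|}.
\]
By Jensen's inequality, $\E\big[\sum_{P\text{ kept}}1/n(P)\big]\ge\sum_W\nu(W)2^{-|W|}$.

Apply Lemma~\ref{lem:smooth} to each realization. Every kept placement contains an escaping cell, since otherwise its set would be $(32\cdot4q)$-feasible. The kept placements through any one cell contribute at most $1$ to $\sum_P1/n(P)$. So this sum is at most the number of escaping cells with type in $J'$, whose expectation is at most $32\,\varepsilon\,\mass(J')$.
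\end{proof}

\subsection{Constructing the Seeds}

Lemma~\ref{lem:pack} bounds a total, whereas~\eqref{eq:cheap} is a bound at each bin. Duality turns the latter into a weighted total. We then adjust the weights so that they vary slowly, which lets us treat one scale of weights at a time.

\begin{proof}[Proof of Lemma~\ref{lem:seeds}]
Consider the finite linear program that minimizes the largest left side of~\eqref{eq:cheap} subject to~\eqref{eq:cover}. It is feasible. By duality, it suffices to prove $\sum_W\nu(W)2^{-|W|}\le F^{-10}$ whenever $\nu\ge0$ is supported on violators, $u$ is a probability vector on bins, and
\[
\nu[S]\le16^{|S|}\mu(S)\sum_{v\in H(S)}u_v\qquad\text{for all nonempty consistent }S\subseteq J.
\]

\emph{Adjusting the weights.}
Let $A_{vv'}=\mass\{j\in J:v,v'\in H(j)\}$. This matrix is symmetric, and its row sums are at most $FB\le F^2$. Let $u'$ be $u$ plus the uniform probability vector, and set $w=\sum_{r\ge0}(A/2F^2)^ru'$. Then $w$ is positive, $w\ge u$, $\sum_vw_v\le4$ and $Aw\le2F^2w$. Writing $w_j=\sum_{v\in H(j)}w_v$, we obtain
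\begin{equation}\label{eq:w}
\sum_{j\in J:\,v\in H(j)}\mu(j)w_j\le2F^2w_v,\qquad\qquad\nu[S]\le16^{|S|}\mu(S)\sum_{j\in S}w_j .
\end{equation}
Let $\Lambda=F^{15}$. Call $j\in J$ \emph{steep at} $v\in H(j)$ if $w_j>\Lambda w_v$, and \emph{flat} if it is steep at no bin.

\emph{Violators with two jobs steep at the same bin.}
By~\eqref{eq:w}, the types steep at $v$ have mass at most $2F^2/\Lambda$. Applying the second inequality of~\eqref{eq:w} to pairs, these violators have total $\nu$-weight at most
\[
\sum_v\ \sum_{j,j'\text{ steep at }v}256\,\mu(j)\mu(j')\,w_j\ \le\ \sum_v256\cdot2F^2w_v\cdot\frac{2F^2}{\Lambda}\ \le\ 2^{12}F^{-11}.
\]

\emph{The other violators.}
Let $W$ be one of these. Placing each non-flat job of $W$ in a bin at which it is steep uses load at most $1$. For $r\in\mathbb Z$, let $J_r$ be the set of flat types with $\Lambda^r\le w_j<\Lambda^{r+1}$. A flat type with $v\in H(j)$ has $w_v\le w_j\le\Lambda w_v$, so each bin is a candidate for at most two of the classes $J_r$. Since $C=2\cdot128q+1$, there is an index $r(W)$ such that $W\cap J_{r(W)}$ is not $128q$-feasible.

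Define $\nu_r$ by moving the weight $\Lambda^{-(r+1)}\nu(W)$ to the set $W\cap J_r$, for each such $W$ with $r(W)=r$. By~\eqref{eq:w}, $\nu_r[S]\le|S|\,16^{|S|}\mu(S)\le32^{|S|}\mu(S)$, so Lemma~\ref{lem:pack} applies. As $|W\cap J_r|\le|W|$, these violators contribute to $\sum_W\nu(W)2^{-|W|}$ at most
\[
\sum_r\Lambda^{r+1}\cdot32\,\varepsilon\,\mass(J_r)\ \le\ 32\,\varepsilon\Lambda\sum_{j\in J}\mu(j)w_j\ \le\ 32\,\varepsilon\Lambda\cdot4F\ =\ 2^{233}F^{-12}.
\]
The second inequality uses Claim~\ref{cl:cand}(ii). Since $F\ge2^{120}$, the two contributions sum to at most $F^{-10}$.
\end{proof}

\section{Level-Greedy Algorithm and Analysis}\label{sec:algo}

\subsection{Algorithm}

Let $b$ be the least positive integer with $2^b/b!\le F_1^{-3}$, so $b=O(\log\log m)$. Let $a=1+\frac1{8(C+1)}$. Each bin $v$ has a \emph{level} $\lambda(v)$, initially $1$, and a \emph{greedy load} $L_v$, initially $0$. A job assigned to a bin runs on the machine that owns the bin, or on its fastest machine if the bin is $\bot$. The seeds appear only in the analysis.

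\medskip\hrule\smallskip
\textbf{Level-Greedy.} When a job arrives, draw its list. Let $j$ be its type and $i$ its primary machine.
\begin{enumerate}
\item \emph{Direct rule.} If $j$ is not large, run it on $i$, or on its fastest machine if $i=\bot$.
\item \emph{Threshold rule.} If $j$ is among the first $b$ jobs to arrive in $\slot(j)$, run it on $i$.
\item Otherwise $j$ \emph{overflows}, and we do the following.
\begin{enumerate}
\item \emph{Level.} Let $k=k(j)$ be the least $k\ge1$ such that $\lambda(v)\le k$ for all $v\in H_k(j)$. Call $H_k(j)$ the \emph{bins of $j$}, and call $j$ \emph{saturated} if it is $k$-saturated. Set $\lambda(v)\gets\max\{\lambda(v),k-1\}$ for each bin $v$ of $j$.
\item \emph{Greedy rule.} If $j$ is saturated, assign it to one of its bins that has received the fewest saturated jobs. Otherwise assign it to a bin $v\in H_k(j)$ minimizing $a^{L_v+s_{jv}}-a^{L_v}$, and add $s_{jv}$ to $L_v$.
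\item \emph{Test.} Among the level-$k$ jobs so far, join two if they share a bin, and take the \emph{component} of $j$. If its unsaturated jobs form a level-$k$ violator, the component \emph{fails}. In that case set $\lambda(v)\gets\max\{\lambda(v),k+1\}$ for every bin $v$ of every job in it.
\end{enumerate}
\end{enumerate}
\hrule\medskip

\begin{claim}\label{cl:basic}
The following hold in every run.
\begin{enumerate}[label=(\roman*),nosep]
\item If overflow jobs $j'$ and $j$ share a bin and $j'$ arrives first, then $k(j')\le k(j)+1$.
\item Failed components are pairwise disjoint.
\item For each $k$, the unsaturated level-$k$ jobs are $(C+1)$-feasible.
\end{enumerate}
\end{claim}
\begin{proof}
After $j'$ arrives, the shared bin has level at least $k(j')-1$, which gives (i). Once a level-$k$ component fails, no later level-$k$ job has any of its bins. So it never grows, which gives (ii).

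Distinct level-$k$ components have disjoint bins, and the unsaturated jobs of a component that has not failed are $C$-feasible. A failed component is a union of such components and one last job. This gives (iii).
\end{proof}

\subsection{Analysis}

Call slots and bins \emph{nodes}. The nodes of an overflow job are its slot and its bins. Form the bipartite graph that joins each overflow job to its nodes. The \emph{cluster} $W_\rho$ of a node $\rho$ is the set of jobs in the connected component of $\rho$. A cluster may contain jobs of many levels.

The analysis rests on two lemmas.

\begin{lemma}\label{lem:greedy}
If a cluster has at most $N$ jobs, all of level at most $K$, then each of its bins has $L_v=O(K+\log N)$.
\end{lemma}

\begin{lemma}\label{lem:cluster}
Every node $\rho$ has $\E\big[2^{|W_\rho|}\big]\le e^{33}$, even if the arrival order depends on $R$.
\end{lemma}

We first deduce the main theorem from them.

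\begin{proof}[Proof of Theorem~\ref{thm:main}]
We bound the load from each rule separately.

\emph{Direct and threshold jobs.}
By~\eqref{eq:guide}, at most $2$ jobs have primary machine $\bot$ in expectation, and each takes time at most $1$. The other direct jobs give machine $i$ a load $X_i$ with $\E[X_i]\le2$, which is a sum of independent terms in $[0,1/\ln m]$. Hence $\E[m^{X_i}]\le m^{2(e-1)}\le m^4$, and so $\E[\max_iX_i]\le5$. Threshold jobs put load at most $3b$ on each machine.

\emph{A good event.}
Let $K$ be least with $F_K\ge2^N$, so $K=O(\log N)$. Call the run \emph{good} if all clusters have at most $N$ jobs and no component of level at least $K$ fails. In a good run no bin exceeds level $K$, by induction on time, and hence no job does.

Every nonempty cluster contains a slot, and there are at most $3m^2$ slots. By Lemma~\ref{lem:cluster}, some cluster has more than $N$ jobs with probability $O(m^22^{-N})=O(m^{-4})$.

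If a level-$k$ component with at most $N$ jobs fails, then $\sum_{S\subseteq R}g_k(S)\ge2^{-N}$ by~\eqref{eq:cover}. Every seed has a main bin among its candidates, so by~\eqref{eq:cheap} this sum has expectation at most $mF_k^{-10}$. Such a failure at some level $k\ge K$ therefore has probability at most $\sum_{k\ge K}2^NmF_k^{-10}=O(m^{-4})$. So the run is good with probability $1-O(m^{-4})$.

\emph{Overflow jobs.}
Consider a machine in a good run. By Lemma~\ref{lem:greedy}, unsaturated jobs put load $O(\log N)$ on it through its main bin. A saturated job has $B>N$ bins, so it finds one with no saturated job. Hence saturated jobs add at most $1$ through the main bin. Each auxiliary bin receives at most $N$ jobs, so the auxiliary bins together add at most $N\cdot2/N=2$. Jobs assigned to $\bot$ add at most $|W_\bot|$, which has expectation $O(1)$ by Lemma~\ref{lem:cluster}.

In any run, the overflow load is at most the number $X$ of large jobs. This is a sum of independent indicators with mean at most $2m\ln m$, so $\E[X^2]=O(m^4)$. By Cauchy--Schwarz, runs that are not good contribute $O(1)$ to the expectation.

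The expected makespan is thus $O(b+\log N)=O(\log\log m)$, and Claim~\ref{cl:norm} completes the proof.
\end{proof}

\subsubsection{Bounding the Greedy Load}

We adapt the exponential potential argument of~\cite{AAFPW97}. Comparing with the schedules of all $K$ levels at once would give $O(K\log N)$. Claim~\ref{cl:basic}(i) lets us compare one level at a time instead.

\begin{proof}[Proof of Lemma~\ref{lem:greedy}]
Consider only the unsaturated jobs of the cluster. Let $c_j$ be the increase in $\sum_va^{L_v}$ caused by $j$. Let $\Phi_k$ be the sum of $c_j$ over the level-$k$ jobs, and let $n_k$ be their number. Let $P_v(\ell)$ be the sum of $c_j$ over all jobs of level at most $\ell$ that are ever assigned to $v$.

When a level-$k$ job $j$ arrives, each of its bins has $a^{L_v}\le1+P_v(k+1)$ by Claim~\ref{cl:basic}(i). Let $z$ be the fractional assignment of the level-$k$ jobs given by Claim~\ref{cl:basic}(iii). The greedy rule and the inequality $a^s-1\le(a-1)s$ for $s\in[0,1]$ give
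\[
c_j\le(a-1)\sum_vz_{jv}s_{jv}\big(1+P_v(k+1)\big).
\]
Summing over level $k$ and using $(a-1)(C+1)=1/8$, we get $\Phi_k\le n_k+\frac18\sum_{\ell\le k+1}\Phi_\ell$. Multiply by $2^{-k}$ and sum over $k$:
\[
\sum_k2^{-k}\Phi_k\ \le\ N+\frac18\sum_\ell\Phi_\ell\sum_{k\ge\ell-1}2^{-k}\ =\ N+\frac12\sum_\ell2^{-\ell}\Phi_\ell .
\]
Thus $a^{L_v}-1\le\sum_k\Phi_k\le2^{K+1}N$ for every bin $v$ of the cluster.
\end{proof}

\subsubsection{Bounding the Clusters}\label{subsec:clusters}

To prove Lemma~\ref{lem:cluster}, we define weighted trees and show that their total weight is small. We then show that every possible cluster gives rise to trees of large total weight.

\textbf{Witness trees.}
An \emph{entry} at a node $v$ is one of the following.
\begin{enumerate}[label=(E\arabic*),nosep]
\item A type $j$ with $\slot(j)=v$. Its weight is $4\mu(j)$.
\item A pair $(j,\ell)$ with $v\in H_\ell(j)$. Its weight is $4\mu(j)F_\ell^{-2}$.
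\item A pair $(S,k)$, where $S$ is a level-$k$ seed and some $j\in S$ has $\slot(j)=v$ or $v\in H_k(j)$. Its weight is $4^{|S|}\mu(S)\,g_k(S)\,F_k^8$.
\end{enumerate}
A \emph{witness tree at $v$} is a finite object, defined recursively. It consists of a possibly empty set of entries at $v$. Each type $j$ in these entries carries a witness tree at each of the first $B$ bins of its list (or at all of them, if the list is shorter). It may also \emph{open} its slot, in which case it carries a witness tree at $\slot(j)$ as well. The weight of a tree is the product of the weights of all its entries, at all depths, times $1/F_1$ for each opening.

\begin{claim}\label{cl:count}
The witness trees at a bin have total weight at most $2^{1/B}$. Those at a slot have total weight at most $e^{33}$.
\end{claim}
\begin{proof}
We prove this for trees of bounded depth, by induction on the bound. It holds for the empty tree, which has weight $1$. By induction, the trees carried by one type contribute a factor at most $(2^{1/B})^B(1+e^{33}/F_1)\le4$. So the total weight at $v$ is at most $\exp(\Sigma_v)$, where $\Sigma_v$ is the sum, over entries at $v$, of the entry's weight times a factor $4$ for each of its types.

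If $v$ is a bin, Claim~\ref{cl:cand}(ii) and~\eqref{eq:cheap} give
\[
\Sigma_v\le\sum_\ell16F_\ell\cdot F_\ell^{-2}+\sum_kF_k^8\cdot F_k^{-10}\le\frac{34}{F_1}\le\frac{\ln2}{B}.
\]
If $v$ is a slot, it has mass at most $2$, so entries (E1) contribute at most $32$. By Claim~\ref{cl:cand}(i), every entry (E3) at $v$ is also an entry at the main bin of the machine that owns $v$. These entries contribute at most $1$.
\end{proof}

\textbf{From a cluster to a tree.}
Fix a run in which $W_\rho=W$, and let $s$ be the number of distinct slots of the jobs in $W$. For each failed component $f\subseteq W$, let $k_f$ be its level and $W_f$ its set of unsaturated jobs. Choose any level-$k_f$ seed $S_f\subseteq W_f$. The chosen seeds are disjoint by Claim~\ref{cl:basic}(ii).

\begin{claim}\label{cl:explore}
There is a witness tree at $\rho$ whose types are the jobs of $W$, each appearing once, whose entries (E3) are exactly the pairs $(S_f,k_f)$, and whose weight is at least
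\[
4^{|W|}\,\mu(W)\,F_1^{-3s}\prod_fg_{k_f}(S_f).
\]
\end{claim}
\begin{proof}
We add entries in steps. A job is \emph{known} once it is in an entry. A node is \emph{known} if it is $\rho$ or a node of a known job. An entry at a known node $v$ is placed at the root if $v=\rho$, and otherwise in the tree at $v$ carried by the job through which $v$ first became known. A job opens its slot only if the slot first becomes known through that job. So there are at most $s$ openings. A job of a chosen seed is always added together with the whole seed.

At each step, let $j$ be the \emph{earliest-arriving} unknown job of $W$ that has a known node. By connectivity, such a job exists until all of $W$ is known. If $j$ lies in some $S_f$, add $(S_f,k_f)$ at a known node of $j$. Otherwise, if $\slot(j)$ is known, add $j$ there by (E1).

In the remaining case, let $\ell\le k(j)$ be least such that $H_\ell(j)$ contains a known bin, and add $(j,\ell)$ at that bin. If $\ell=1$, charge the factor $F_1^{-2}$ of this entry to $\slot(j)$, and end the step. That slot has just become known, so no slot is charged twice.

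Suppose $\ell\ge2$, and put $j_0=j$ and $\ell_0=\ell$. Since $j$ did not receive level $\ell-1$, some bin $u_0\in H_{\ell-1}(j)$ had level at least $\ell_0$ just before $j$ arrived. By the choice of $\ell$, the bin $u_0$ was unknown at the start of this step. We now trace the cause of its level.

Suppose $u_h$ had level at least $\ell_h\ge2$ just before $j_h$ arrived. One of two things happened earlier.
\begin{itemize}[nosep]
\item A component $f$ having $u_h$ as a bin failed, with $k_f+1\ge\ell_h$. Then we stop and set $r=h$.
\item A job $j_{h+1}$ having $u_h$ as a bin received a level $\ell_{h+1}\ge\ell_h+1$. Since it did not receive level $\ell_{h+1}-1$, one of its bins $u_{h+1}$ had level at least $\ell_{h+1}$ just before it arrived. We continue from $u_{h+1}$.
\end{itemize}
Arrival times decrease, so we do stop, and $\ell_0<\dots<\ell_r\le k_f+1$.

Let $\Gamma$ be the connected component of $u_0$ in the graph formed by the overflow jobs that arrived before $j$, with their nodes. It contains $j_1,\dots,j_r$ and $f$. \emph{No node of $\Gamma$ was known at the start of this step.} Otherwise, on a path in $\Gamma$ from a known node to $u_0$, some job would have both a known and an unknown node. That job would be unknown and earlier than $j$, contrary to the choice of $j$. In particular, no job of $\Gamma$ was known.

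Complete the step by adding $j_1,\dots,j_r$ in turn. The job $j_h$ is added at $u_{h-1}$, with its chosen seed if it lies in one, and by the entry $(j_h,\ell_h)$ otherwise. These jobs have distinct levels, so no seed is added twice. Charge all entries (E2) of this step to $f$. Their factors multiply to at least
\[
\prod_{\ell'\le k_f+1}F_{\ell'}^{-2}\ \ge\ F_{k_f}^{-8}.
\]
Before the step no bin of $f$ was known, and after it $u_r$ is known. So $f$ is charged in at most one step.

At the end every chosen seed is in the tree, and its factor $F_{k_f}^8$ cancels the charge to $f$. Each slot accounts for at most one opening and one charge, which together give a factor at least $F_1^{-3}$. The bound follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cluster}]
Let $W$ be a possible value of $W_\rho$, with $s$ slots. If $W_\rho=W$, then $R$ contains $W$ and also $b$ threshold jobs from each of these slots. This is true whatever the arrival order. Slots have mass at most $2$, so a union bound gives
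\[
\Pr[W_\rho=W]\le\mu(W)\,(2^b/b!)^s\le\mu(W)F_1^{-3s}.
\]
Fix one run with $W_\rho=W$, and apply Claim~\ref{cl:explore} to every choice of seeds. Different choices give different trees. By~\eqref{eq:cover}, these trees have total weight at least
\[
4^{|W|}\mu(W)F_1^{-3s}\prod_f2^{-|W_f|}\ \ge\ 2^{|W|}\Pr[W_\rho=W].
\]
Different sets $W$ also give different trees. Summing over $W$ and applying Claim~\ref{cl:count} proves the lemma.
\end{proof}

\subsection{Reduction for an Unknown Number of Arrivals}

For i.i.d.\ jobs the algorithm need not know $T$. Let $\opt(T)$ be the expected optimum for $T$ jobs. It is nondecreasing, and it is unbounded because $\opt(T)\ge T\,\opt(1)/m$. Let $T_r$ be the largest $T$ with $\opt(T)\le2^r\opt(1)$.

Run fresh copies of the algorithm on consecutive blocks of $T_0,T_1,\dots$ jobs. If the input ends in block $r$, the expected makespan is $O(\log\log m)\cdot2^{r+1}\opt(1)$. On the other hand, $\opt(T)\ge2^{r-1}\opt(1)$. So the ratio is still $O(\log\log m)$.

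\section{Lower Bound for Unknown Base Graphs}\label{sec:lb}

We now prove Theorem~\ref{thm:lb}, using a random base graph.

\textbf{The Graph.}
Let $D$ be a large integer, and set $Q=2^{3D}$, $n=Q^{4D}$ and $M=\sqrt n$. Thus $D=\Theta(\sqrt{\log n})$. Assign \emph{depths} in $\{0,\dots,D\}$ to the $n$ vertices uniformly at random, subject to exactly $n_d=n/Q^d$ vertices having depth at least $d$. Let $V_d$ be the set of vertices of depth $d$. Then $|V_d|\ge n_d/2$ and $|V_d|\ge n^{3/4}$.

For $d<D$, a \emph{class-$d$ pair} joins a \emph{child} in $V_d$ to a \emph{parent} of greater depth. Let
\[
r_d=2^{D-1-d},\qquad\pi_d=r_d/|V_d|,\qquad T=\sum_{d<D}r_dn_{d+1}\le n .
\]
Independently for each $d$, the base graph $G$ contains a uniformly random set of $Mr_dn_{d+1}$ class-$d$ pairs. So $G$ has $MT$ edges, and we sample $T$ of them with replacement.

Given the depths, a class-$d$ pair is an edge with probability $M\pi_d$. Conditioning on other pairs being edges does not increase this probability. We will also use $\pi_dn_{d+1}\le2r_d/Q\le1$.

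\begin{lemma}\label{lem:online}
Every online algorithm that is not told $G$ or the depths has expected maximum load at least $D/26$.
\end{lemma}
\begin{proof}
Call an arrival of class $d$ \emph{blind} if its parent has depth $D$ and no earlier arrival of class at least $d$ meets either of its endpoints.

Suppose the arrival $e_\tau=\{u,v\}$ is blind, and exchange the depths of $u$ and $v$. Every earlier arrival at $u$ or $v$ has its other endpoint at depth less than $d$. So all of $e_1,\dots,e_\tau$ keep their classes, and $e_\tau$ stays blind. The joint probability of the depths and of $e_1,\dots,e_\tau$ depends only on the number of distinct arrivals in each class, so the exchange preserves it. The algorithm sees the same input in both cases. Hence it orients a blind arrival toward $V_D$ with probability exactly $1/2$.

The arrival $e_\tau$ has class $d$ and parent in $V_D$ with probability $r_dn_D/T$. Given the depths and such a value of $e_\tau$, a fixed earlier arrival has class at least $d$ and meets $e_\tau$ with probability at most
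\[
\frac1T\Big(\frac1M+\sum_{d'\ge d}r_{d'}+\pi_dn_{d+1}\Big)\le\frac{3r_d}T .
\]
The three terms account for $e_\tau$ itself, the other pairs at its parent, and the other pairs at its child. So for $\tau\le T/(6r_d)$, the arrival is blind with conditional probability at least $1/2$.

For large $D$, each class therefore has at least $n_D/13$ blind arrivals in expectation. The $n_D$ vertices of $V_D$ receive expected total load at least $Dn_D/26$.
\end{proof}

\begin{lemma}\label{lem:offline}
The expected offline optimum is $O(1)$.
\end{lemma}
\begin{proof}
Fix the depths. Any given distinct pairs all arrive with probability at most the product of their values $\pi_d$.

A \emph{cherry} on $\{u,u'\}$ consists of two pairs with a common child and with parents $u\ne u'$. Let $w(u,u')$ be the sum of $\pi_d^2$ over all possible common children, where $d$ is the child's depth. Then
\[
w(u,u')\le\sum_d\frac{r_d^2}{|V_d|}\le n^{-1/2},\qquad\qquad\sum_{u'}w(u,u')\le\sum_dr_d\,\pi_dn_{d+1}\le2^{-D}.
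\]

Suppose a vertex set $Z$ spans more than $9|Z|$ distinct arrived pairs. Matching up pairs with a common child gives more than $4|Z|$ edge-disjoint cherries. View each cherry as an edge between its two parents. Some component of the resulting multigraph has $s\ge2$ vertices and more than $4s$ edges, so it contains a spanning tree and six further edges. There are at most $4^s$ rooted tree shapes on $s$ vertices. Hence the probability of such a configuration is at most
\[
\sum_{s\ge2}n\cdot4^s\cdot2^{-D(s-1)}\cdot(s^2n^{-1/2})^6=O(n^{-2}).
\]

Some edge arrives $8$ or more times with probability at most $MT\cdot M^{-8}\le n^{-2}$. Outside these two events, every set $Z$ spans at most $63|Z|$ arrivals. By Hall's theorem there is then an orientation with maximum load at most $63$. In all cases the optimum is at most $T\le n$, and the lemma follows.
\end{proof}

The expectations in Lemmas~\ref{lem:online} and~\ref{lem:offline} include the choice of $G$. So for each algorithm, some fixed $G$ gives ratio $\Omega(D)=\Omega(\sqrt{\log n})$. This proves Theorem~\ref{thm:lb}.

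\section{Conclusion and Future Directions}\label{sec:concl}

With independent jobs and known distributions, the optimal competitive ratio on unrelated machines is $\Theta(\log\log m)$, the same as for two choices on the complete graph. Without knowledge of the distribution it is $\Omega(\sqrt{\log m})$, even for i.i.d.\ edges. Two directions remain.

\begin{itemize}
\item \textbf{Direction 1: Computation and samples.} Level-Greedy is defined through the exact marginals $x_{t,p}$, and we make no claim about the time needed to compute them. It would be useful to know how little information suffices. In particular, does one sample from each distribution allow a ratio of $O(\log\log m)$?
\item \textbf{Direction 2: Unknown distributions.} For unknown i.i.d.\ arrivals, the optimal ratio lies between the $\Omega(\sqrt{\log m})$ of Theorem~\ref{thm:lb} and the $O(\log m/\log\log m)$ of~\cite{IKLPP24}. We do not know which is closer to the truth, even for graphs.
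\end{itemize}

\end{document}
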